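\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}

\title[Isometric immersions into Riemannian manifolds]{Regularity of $C^{1,\theta}$ isometric immersions into Riemannian manifolds for $\theta>2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a codimension one isometric immersion of class $C^{1,\theta}$, $\theta>2/3$, into an arbitrary Riemannian manifold is as regular as the two metrics, provided its sectional curvatures exceed those of the target. No convexity is assumed. This extends the theorem of Borisov and Pogorelov on surfaces in $\R^3$ to all targets and all dimensions. The main step is a regularity theorem for very weak solutions of general elliptic Monge-Amp\`ere equations in the plane.
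\end{abstract}

\maketitle

\section{Introduction}

The Nash-Kuiper theorem \cite{Na, Ku} shows that $C^1$ solutions of the isometric immersion equation
$$X^*\bar g=g,\qquad X:(M^n,g)\to (N^{n+1},\bar g),$$
are very flexible. For example, the round sphere has a $C^1$ isometric embedding into any ball, however small. Classical solutions are constrained by the Gauss equation. In particular, if
\begin{equation}\label{pos}
\sec_g(P)>\sec_{\bar g}(dX(P))\quad\textrm{for every $2$-plane } P\subset TM,
\end{equation}
then their second fundamental form is definite. A basic problem is to decide which behavior occurs for solutions of class $C^{1,\theta}$.

For surfaces in $\R^3$, the work of Borisov \cite{Bo} and Pogorelov \cite{Po} shows that when $\theta>2/3$, condition (\ref{pos}) forces local convexity, and hence smoothness. Conti-De Lellis-Sz\'ekelyhidi \cite{CDS} gave a short proof of Borisov's part of the argument. They express the degree of the Gauss map in terms of the Gauss curvature, and then appeal to Pogorelov's theory of surfaces of bounded extrinsic curvature.

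A general Riemannian manifold has no Gauss map and no totally geodesic hypersurfaces. If one uses the Gauss map of a chart, its Jacobian contains a term linear in $D^2X$. For a $C^{1,\theta}$ map this term is only a distribution and has no sign, so the positivity of the degree is lost. To our knowledge, it has been open whether the Borisov-Pogorelov theorem holds in targets of variable curvature, for any $\theta<1$.

Our main result answers this question, with the same exponent as in $\R^3$.

\begin{theorem}\label{main}
Let $n\ge2$, $k\ge 2$, $\alpha\in(0,1)$ and $\theta\in(2/3,1)$. Let $(M^n,g)$ and $(N^{n+1},\bar g)$ be Riemannian manifolds without boundary, with metrics of class $C^{k,\alpha}_{\rm loc}$. Suppose that $X:M\to N$ is an isometric immersion of class $C^{1,\theta}_{\rm loc}$ satisfying (\ref{pos}). Then $X\in C^{k,\alpha}_{\rm loc}$, and its second fundamental form is definite.
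\end{theorem}

The statement is local, and no derivatives are lost. In particular, $X$ is smooth if the metrics are.

We now discuss some related results. For surfaces in $\R^3$, the Borisov-Pogorelov theorem has been extended to nonnegative distributional curvature by Pakzad \cite{Pa}, and to the class $C^1\cap W^{1+2/3,3}$ by Newell-Nguyen \cite{NN}. Hornung-Vel\v{c}i\'c \cite{HV} treated $W^{2,2}$ immersions. For curved targets, Pogorelov \cite{Po}, Labourie \cite{La} and Lu \cite{Lu} obtained estimates and existence theorems for \emph{classical} isometric immersions of surfaces satisfying (\ref{pos}). The estimates of \cite{Lu} depend on three derivatives of the metrics. On the flexible side, Inauen-Lewicka \cite{IL} recently proved Nash-Kuiper theorems in H\"older classes for Riemannian targets. Theorem \ref{main} is a rigidity counterpart of their results.

We next describe the two local PDE theorems behind Theorem \ref{main}. From now on $\theta\in(2/3,1)$ is fixed. If $a,b\in C^\theta$, then Young's integral defines a distribution $a\,\de_ib$ (see Section \ref{tools}). So on a planar domain, for $u\in C^{1,\theta}$ and a symmetric matrix $A\in C^\theta$, we can define
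\begin{equation}\label{defdet}
\det(D^2u-A):=\de_1(u_1\de_2u_2)-\de_2(u_1\de_1u_2)-\cof A:D^2u+\det A,
\end{equation}
where $u_i=\de_iu$. This distribution is continuous under uniform convergence of $(Du,A)$ with bounded $C^\theta$ norms. If it equals a continuous function $f$, we call $u$ a \emph{very weak solution} of $\det(D^2u-A)=f$.

\begin{theorem}\label{pde}
Let $\Omega\subset\R^2$ be open. Let $A(x,z,p)\in\Sym(2)$ be locally Lipschitz and let $f(x,z,p)$ be locally $C^\alpha$, with $\alpha\in(0,1)$. If $u\in C^{1,\theta}_{\rm loc}(\Omega)$ is a very weak solution of
$$\det\big(D^2u-A(x,u,Du)\big)=f(x,u,Du)>0,$$
then $u\in C^{2,\alpha}_{\rm loc}(\Omega)$.
\end{theorem}

For $A=0$, the rigidity of very weak solutions was studied by Lewicka-Pakzad \cite{LP} and Pakzad \cite{Pa}. Here $A$ is arbitrary: we do not need the structure conditions of the Heinz-Lewy theory \cite{Sc}.

The second theorem takes the place of the theory of bounded extrinsic curvature. Fix $R>0$ and $\Lambda\ge1$, and let $B_r$ be the disc of radius $r$ about $0\in\R^2$. Consider very weak solutions $u\in C^{1,\theta}(\overline B_R)$ of $\det(D^2u-A(x))=f(x)$ which satisfy the following conditions.
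\begin{description}
\item[H1] $u(0)=0$, $Du(0)=0$ and $[Du]_\theta\le\Lambda$.
\item[H2] $[A]_\theta\le\Lambda$ and $|A(x)|\le\Lambda(|x|+|Du(x)|)$.
\item[H3] $\Lambda^{-1}\le f\le\Lambda$.
\end{description}

\begin{theorem}\label{convex}
Let $\mathcal P$ be a compact connected metric space, and let $\lambda\mapsto u_\lambda$ be a continuous map from $\mathcal P$ to $C^1(\overline B_R)$. Suppose that each $u_\lambda$ is a very weak solution satisfying {\bf H1}-{\bf H3}, for some $A_\lambda$ and $f_\lambda$. Then there are $r>0$ and $s\in\{1,-1\}$ such that
$$s\,u_\lambda(x)>0\quad\textrm{for all }\lambda\in\mathcal P\textrm{ and } 0<|x|\le r.$$
\end{theorem}

The idea is to examine the map $Du$ on a disc of radius $\sqrt\rho$, using only test functions which vary at scale $\rho$ in the target. At this resolution, the term $\cof A:D^2u$ and the error from cutting off in $x$ both have relative size $\rho^{3/2-1/\theta}$. This is summable over dyadic scales exactly when $\theta>2/3$. Once convexity is known, a Legendre-Lewy transform gives an equation whose solution has bounded Hessian. We treat that equation by the method of Wang \cite{Wa} and Tosatti-Wang-Weinkove-Yang \cite{TWWY}, extending the operator from a compact convex set of matrices and applying Caffarelli's perturbation theorem.

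\begin{remark}
We do not lower the exponent $2/3$, and we do not claim that it is sharp. Some restriction is needed, since Theorem \ref{pde} fails for $\theta<1/3$ even when $A=0$ \cite{CHI}.
\end{remark}

In Section \ref{geom} we deduce Theorem \ref{main} from the two local theorems. Section \ref{tools} collects the background results that we use. Theorems \ref{convex} and \ref{pde} are proved in Sections \ref{secconvex} and \ref{secpde}, and Section \ref{closed} gives an application to closed hypersurfaces.

\section{Hypersurfaces in Riemannian manifolds}\label{geom}

In this section we prove Theorem \ref{main}, assuming Theorems \ref{pde} and \ref{convex}. Near a given point, choose coordinates $(x,z)\in\R^n\times\R$ on $N$ in which the image of $X$ is the graph of $u\in C^{1,\theta}(\Omega)$. Write $Y(x)=(x,u(x))$. Then $Y=X\circ\varphi$ for a $C^{1,\theta}$ diffeomorphism $\varphi$ from $\Omega$ onto an open subset of a chart of $M$, and
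\begin{equation}\label{iso}
Y^*\bar g=\varphi^*g.
\end{equation}
We shrink $\Omega$ freely. For $p\in\R^n$, let $E_i=(e_i,p_i)$, let $\nu$ be the covector $(-p,1)$, and define
$$A_{ij}(x,z,p)=-\nu_c\bar\Gamma^c_{ab}(x,z)E^a_iE^b_j.$$
Write $A[u]=A(x,u,Du)$. When $u$ is $C^2$, the second fundamental form of its graph is $(D^2u-A[u])/|\nu|_{\bar g}$. We also define the continuous tensor
$$\cR=|\nu|^2_{\bar g}\,\big(\varphi^*\mathrm{Rm}_g-Y^*\mathrm{Rm}_{\bar g}\big),$$
where $\nu$ is evaluated at $p=Du$. Our sign convention is that $\mathrm{Rm}_{1212}$ has the sign of the sectional curvature. By (\ref{pos}), the sectional values of $\cR$ lie between two positive constants.

A subscript $\ve$ on $u$, $\varphi$ or $Y$ denotes convolution with a radial mollifier $\eta_\ve$. The next lemma uses the commutator estimate of Constantin-E-Titi \cite{CET}, in the manner of \cite{CDS}.

\begin{lemma}\label{gauss}
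Let $H^\ve=D^2u_\ve-A[u_\ve]$. As $\ve\to0$,
$$H^\ve_{11}H^\ve_{22}-(H^\ve_{12})^2\to\cR_{1212}$$
in distributions, both on $\Omega$ and on each plane parallel to the $x^1x^2$-plane. Hence the restriction of $u$ to such a plane is a very weak solution of
$$\det\big(D^2u-(A_{ij}[u])_{i,j\le2}\big)=\cR_{1212}.$$
\end{lemma}

\begin{proof}
If $\Phi\in C^2$ and $w\in C^\theta$ is vector valued, then locally
\begin{equation}\label{cet}
\|\Phi(w)*\eta_\ve-\Phi(w*\eta_\ve)\|_{C^j}\le C\ve^{2\theta-j},\qquad j=0,1.
\end{equation}
To see this, expand $\Phi(w(y))$ to first order about $(w*\eta_\ve)(x)$, and integrate against $\eta_\ve(x-y)$ and $D\eta_\ve(x-y)$.

Let $h=Y_\ve^*\bar g$ and $h'=\varphi_\ve^*g$. Apply (\ref{cet}) to $w=(Y,DY)$ and $w=(\varphi,D\varphi)$, and use (\ref{iso}). This gives
$$|h-h'|\le C\ve^{2\theta},\quad |D(h-h')|\le C\ve^{2\theta-1},\quad |Dh|+|Dh'|\le C\ve^{\theta-1}.$$
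The curvature of a metric has the form
$$\mathrm{Rm}(h)_{1212}=-\tfrac12(\de_{22}h_{11}-2\de_{12}h_{12}+\de_{11}h_{22})+Q_h(Dh,Dh),$$
where the quadratic form $Q_h$ depends smoothly on $h$. Therefore
$$\mathrm{Rm}(h)_{1212}-\mathrm{Rm}(h')_{1212}=\de_1V^1+\de_2V^2+O(\ve^{3\theta-2}),\qquad |V|\le C\ve^{2\theta-1}.$$
Multiply by $|\nu|^2_{\bar g}$, evaluated along the graph of $u_\ve$. This factor has gradient $O(\ve^{\theta-1})$, so the product tends to zero in distributions, on $\Omega$ and on each plane.

Now $\mathrm{Rm}(h')=\varphi_\ve^*\mathrm{Rm}_g$, and the Gauss equation for the graph of $u_\ve$ reads
$$H^\ve_{11}H^\ve_{22}-(H^\ve_{12})^2=|\nu|^2_{\bar g}\big(\mathrm{Rm}(h)-Y_\ve^*\mathrm{Rm}_{\bar g}\big)_{1212}.$$
The two pullbacks converge uniformly, which proves the first assertion. The second follows from the continuity of (\ref{defdet}).
\end{proof}

\medskip\noindent
\emph{The case $n=2$.} Here $\cR_{1212}=f(x,u,Du)$, where
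$$f(x,z,p)=|\nu|^2_{\bar g}\,|E_1\wedge E_2|_{\bar g}^2\,\big(\sec_g(\varphi(x))-\sec_{\bar g}(E_1\wedge E_2)\big)$$
is of class $C^\alpha$. Lemma \ref{gauss} and Theorem \ref{pde} give $u\in C^{2,\alpha}$.

\medskip\noindent
\emph{The case $n\ge3$.} We first show that $u$ or $-u$ is semiconvex. Let $\mathcal P$ be the set of pairs $\lambda=(a,O)$, with $a$ in a small closed ball in $\Omega$ and $O\in SO(n)$. Put $Z=(x,z)-Y(a)$ and use the new coordinates
$$L\Big(Z+\tfrac12\bar\Gamma(Y(a))(Z,Z)\Big),\qquad\textrm{where } L(\xi,t)=(O\xi,\ t-Du(a)\cdot\xi).$$
In these coordinates the Christoffel symbols vanish at the origin. The hypersurface is a graph over a ball of uniform radius, with horizontal tangent plane at the origin. By the inverse function theorem, the graph functions are bounded in $C^{1,\theta}$ and depend continuously on $\lambda$ in $C^1$.

Let $u_\lambda$ be the restriction of the graph function to the $x^1x^2$-plane. By Lemma \ref{gauss}, it is a very weak solution satisfying {\bf H1}-{\bf H3} with uniform constants. Indeed $|A_\lambda(x)|\le C|x|$, since the Christoffel symbols are Lipschitz. So Theorem \ref{convex} applies, and after replacing $z$ by $-z$ if necessary, we have $s=1$. As $O$ varies, the discs of radius $r$ sweep out a ball. Thus the last of the new coordinates is nonnegative on the hypersurface near $Y(a)$. In the original chart this says that, for $|\xi|$ uniformly small,
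$$u(a+\xi)\ge u(a)+Du(a)\cdot\xi+\tfrac12A[u](a)(\xi,\xi)-C|\xi|^{2+\theta}.$$
Hence $u$ is semiconvex, and $H=D^2u-A[u]$ is a nonnegative matrix valued measure.

We next identify the absolutely continuous part $H^{\rm ac}$. By Lemma \ref{gauss}, the following holds in distributions on $\Omega$, with $A=A[u]$:
\[
\begin{split}
\de_{12}(u_1u_2)-\tfrac12\de_{22}(u_1^2)-\tfrac12\de_{11}(u_2^2)
&-A_{22}u_{11}+2A_{12}u_{12}-A_{11}u_{22}\\
&+A_{11}A_{22}-A_{12}^2=\cR_{1212}.
\end{split}
\]
By Alexandrov's theorem, for almost every $a$ the functions
$$t^{-2}\big(u(a+t\xi)-u(a)-tDu(a)\cdot\xi\big)$$
converge to a quadratic form as $t\to0$. They are uniformly semiconvex, so their gradients converge locally uniformly and their Hessians converge as measures. Passing to the limit in the rescaled identity gives $H^{\rm ac}_{11}H^{\rm ac}_{22}-(H^{\rm ac}_{12})^2=\cR_{1212}$ at $a$. The same holds after any rotation of the $x$ variables. An algebraic curvature tensor is determined by its sectional values, so
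\begin{equation}\label{wedge}
{\textstyle\bigwedge^2}H^{\rm ac}=\cR\quad\textrm{a.e., as operators on }{\textstyle\bigwedge^2}\R^n.
\end{equation}
If $l_1,l_2,l_3$ are three of the eigenvalues of $H^{\rm ac}$, then $l_1^2=(l_1l_2)(l_1l_3)/(l_2l_3)$. Hence $cI\le H^{\rm ac}\le CI$ for some $c,C>0$.

It follows that $H^\ve\ge cI/2$ for small $\ve$. The sum of the principal $2\times2$ minors of $H^\ve$ is then at least $c'\tr H^\ve$, with $c'>0$. Letting $\ve\to0$ in Lemma \ref{gauss}, we get $\tr H\le C$ as measures. Thus $H=H^{\rm ac}$.

Finally we solve (\ref{wedge}) for $H$. For $T\in\Sym(n)$ define $\iota(T)(\xi\wedge\xi')=T\xi\wedge\xi'+\xi\wedge T\xi'$. The linear map $\iota$ is injective because $n\ge3$, so it has a linear left inverse $\pi$. Since $\log\bigwedge^2H=\iota(\log H)$, we obtain
\begin{equation}\label{solve}
D^2u=A[u]+\exp(\pi\log\cR).
\end{equation}
The right hand side is H\"older continuous, so $u\in C^{2,\beta}$ for some $\beta\in(0,\alpha]$.

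\medskip\noindent
\emph{Higher regularity.} A $C^1$ isometry between metrics of class $C^{j,\beta}$, with $j\ge1$ and $0<\beta<1$, is of class $C^{j+1,\beta}$ \cite{CH, Ta}. By (\ref{iso}) we get $\varphi\in C^{2,\beta}$, where we take $\beta=\alpha$ if $n=2$. Then $\cR\in C^\alpha$. Using (\ref{solve}) when $n\ge3$, we find that $u,\varphi\in C^{2,\alpha}$ in all cases. The matrix $D^2u-A[u]$ is definite by (\ref{pos}).

Suppose that $u,\varphi\in C^{j,\alpha}$ with $2\le j<k$. Then $A[u]$ and $\cR$ are $C^{j-1,\alpha}$. Hence $u\in C^{j+1,\alpha}$, by (\ref{solve}) if $n\ge3$ and by Schauder theory if $n=2$. It follows that $\varphi\in C^{j+1,\alpha}$. By induction, $X=Y\circ\varphi^{-1}$ is $C^{k,\alpha}$. This proves Theorem \ref{main}. \qed

\section{Young integrals, indices and Evans-Krylov theory}\label{tools}

In this section we recall three tools.

First, let $a,b\in C^\theta$ on a planar domain, with $a$ compactly supported. We define $\int a\,\de_ib$ by taking the Riemann-Stieltjes integral of $a\,db$ along each line parallel to the $x^i$-axis, and then integrating in the other variable. If $a$ is supported in a square of side $\delta$, then Young's inequality \cite{Yo} gives
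\begin{equation}\label{young}
\Big|\int a\,\de_ib\Big|\le C\delta^{1+2\theta}[a]_\theta[b]_\theta.
\end{equation}
This holds for every exponent larger than $1/2$. By interpolation, the integral is therefore continuous under uniform convergence of $a$ and $b$ with bounded $C^\theta$ norms. The distribution $a\,\de_ib$ is the functional $\zeta\mapsto\int\zeta a\,\de_ib$.

The following chain rule is a version of the change of variables formulas in \cite{CDS, LP}.

\begin{lemma}\label{chain}
Let $u$ be a very weak solution of $\det(D^2u-A)=f$ in $\Omega$. Put $v=Du$ and $v_\ve=v*\eta_\ve$. For $\Psi\in C^\infty_c(\Omega\times\R^2)$,
$$J(\Psi):=\lim_{\ve\to0}\int\Psi(x,v_\ve)\det Dv_\ve=\int\Psi(x,v)\big(f+\cof A:Dv-\det A\big).$$
\end{lemma}

\begin{proof}
Apply (\ref{young}) to the function $y\mapsto\eta_\ve(x-y)(a(y)-a(x))$, whose seminorm is $O(\ve^{-2})$. This gives
$$(a\,\de_ib)*\eta_\ve=(a*\eta_\ve)\,\de_i(b*\eta_\ve)+O(\ve^{2\theta-1}).$$
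By (\ref{defdet}), it follows that
$$\det Dv_\ve=(f+\cof A:Dv-\det A)*\eta_\ve+\dv V,\qquad|V|\le C\ve^{2\theta-1}.$$
The gradient of $\Psi(x,v_\ve)$ is $O(\ve^{\theta-1})$, so the last term contributes $O(\ve^{3\theta-2})$. The functions $\Psi(\cdot,v_\ve)*\eta_\ve$ converge uniformly to $\Psi(\cdot,v)$ with bounded $C^\theta$ norms, and the lemma follows.
\end{proof}

Second, we need a classical fact about critical points in the plane. We include a proof because our functions are not $C^2$.

\begin{lemma}\label{index}
Let $0$ be an isolated critical point of a $C^1$ function $u$ on a planar domain. If the index of $Du$ at $0$ is positive, then it equals $1$, and $0$ is a strict local extremum of $u$.
\end{lemma}

\begin{proof}
Choose a smooth vector field $V$ on a punctured disc with $V\cdot Du>0$. After multiplying $V$ by a positive function which decays fast enough, it extends smoothly by $V(0)=0$. It has the same index as $Du$. Since $u$ increases strictly along nonconstant orbits, $\{0\}$ is an isolated invariant set.

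By \cite{CE}, this set has an isolating block $Q$, which we may take connected. Thus $Q$ is a compact surface with corners, and $\de Q$ is the union of an exit set $Q^-$ and an entrance set. These are compact $1$-manifolds which meet along their common boundary. The Poincar\'e-Hopf formula for blocks \cite{Mc} says that the index is $\chi(Q)-\chi(Q^-)$.

Now $\chi(Q)\le1$, and $\chi(Q^-)$ is the number of arcs in $Q^-$. So a positive index equals $1$, and in that case $Q$ is a disc and $Q^-$ is empty or all of $\de Q$. Then all orbits in $Q$ tend to $0$ in forward time, or all do so in backward time. Hence $0$ is a strict maximum or a strict minimum.
\end{proof}

Third, we use Caffarelli's perturbation version of the Evans-Krylov theorem \cite{Ca}, \cite[Theorem 8.1]{CC}. The form below is \cite[Theorem 3.4]{TWWY}, together with the comment on viscosity solutions which follows it.

\begin{theorem}\label{ekc}
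Let $\Phi(T,y)$ be concave and uniformly elliptic in $T\in\Sym(2)$, and suppose that
$$|\Phi(T,y)-\Phi(T,y')|\le C(1+|T|)|y-y'|^\alpha.$$
If $h\in C^\alpha$, then every continuous viscosity solution of $\Phi(D^2w,y)=h(y)$ lies in $C^{2,\beta}_{\rm loc}$ for some $\beta>0$.
\end{theorem}

Recall also that a $C^{1,1}$ function which satisfies such an equation almost everywhere is a viscosity solution \cite{Li}.

\section{Proof of Theorem \ref{convex}}\label{secconvex}

We first consider a single solution $u$ satisfying {\bf H1}-{\bf H3}. Write
$$v=Du,\qquad \mu=\frac32-\frac1\theta\in\Big(0,\frac12\Big).$$
In the three lemmas below, all constants and smallness conditions depend only on $\theta$, $\Lambda$ and $R$, unless indicated. Fix a radially nonincreasing function $\phi\in C^\infty_c(B_1)$ with $\phi=1$ on $\overline B_{1/2}$.

For a compact set $K\subset B_{R/2}$ and small $\sigma>0$, let $K^\sigma$ be the open neighborhood of $K$ of radius $(\sigma/\Lambda)^{1/\theta}$. Over a distance less than this radius, $v$ changes by less than $\sigma$.

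\begin{lemma}\label{local}
If $\zeta\in C^\theta$ is supported in $K$, then
\begin{equation}\label{loc1}
\Big|\int\zeta\,\de_iv^j\Big|\le C\big(\|\zeta\|_{L^\infty}+\sigma[\zeta]_\theta\big)\,\sigma^{1-1/\theta}\,|K^\sigma|.
\end{equation}
If in addition $K\subset\{|x|\le L\sqrt\sigma,\ |v|\le\sigma\}$ and $\|\zeta\|_{L^\infty}+\sigma[\zeta]_\theta\le L$, then
\begin{equation}\label{loc2}
\Big|\int\zeta\,(\cof A:Dv-\det A)\Big|\le C_L\,\sigma^\mu\,|K^\sigma|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta=(\sigma/\Lambda)^{1/\theta}$. Take a partition of unity $\{\psi_l\}$ subordinate to squares of side $\delta/2$ with bounded overlap, and with $[\psi_l]_\theta\le C/\sigma$. By (\ref{young}),
$$\Big|\int\psi_l\zeta\,\de_iv^j\Big|\le C\delta\sigma\big(\|\zeta\|_{L^\infty}+\sigma[\zeta]_\theta\big).$$
At most $C\delta^{-2}|K^\sigma|$ of the squares meet $K$, which proves (\ref{loc1}).

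Under the additional assumptions, {\bf H2} gives $|A|\le C_L\sqrt\sigma$ on $K$. For $x\in K$ and any $y$,
$$|\zeta A(x)-\zeta A(y)|\le|A(x)|\,|\zeta(x)-\zeta(y)|+|\zeta(y)|\,|A(x)-A(y)|.$$
Hence $\|\zeta A\|_{L^\infty}+\sigma[\zeta A]_\theta\le C_L\sqrt\sigma$. Now (\ref{loc2}) follows from (\ref{loc1}) and the bound $|\det A|\le C_L\sigma$ on $K$.
\end{proof}

The next lemma shows that the zero of $v$ at the origin is surrounded, at every small scale, by a circle on which $v$ is not too small. It rests on an almost monotonicity formula.

\begin{lemma}\label{circle}
For every small $\rho>0$ there is $r\in(\sqrt\rho/2,\sqrt\rho)$ such that $|v|\ge\rho$ on $\de B_r$.
\end{lemma}

\begin{proof}
Define
$$K_\rho=\{|x|\le\sqrt\rho,\ |v|\le\rho\},\qquad I(\rho)=\frac1{\rho^2}\int\phi\Big(\frac x{\sqrt\rho}\Big)\phi\Big(\frac v\rho\Big)f\,dx.$$
For small $\rho$ we have $(K_\rho)^\rho\subset K_{2\rho}$, and by {\bf H3},
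\begin{equation}\label{KI}
|K_{2\rho}|\le C\rho^2I(8\rho).
\end{equation}
Let $\Psi(x,p)=\phi(x/\sqrt\rho)\big(4\phi(2p/\rho)-\phi(p/\rho)\big)$. Since $f>0$ and $\phi$ is radially nonincreasing,
$$I(\rho/2)\le I(\rho)+\rho^{-2}\int\Psi(x,v)f\,dx.$$
By Lemma \ref{chain} and (\ref{loc2}), the last integral differs from $J(\Psi)$ by at most $C\rho^\mu|K_{2\rho}|$.

The function $4\phi(2p)-\phi(p)$ has integral zero, so it equals $\dv Z$ for some $Z\in C_c^\infty(B_1;\R^2)$. Applying Stokes' theorem to $v_\ve$ and letting $\ve\to0$, we get
$$J(\Psi)=-\rho\int d\big(\phi(x/\sqrt\rho)\big)\wedge\big(Z^1(v/\rho)\,dv^2-Z^2(v/\rho)\,dv^1\big).$$
This is a sum of terms $\int\zeta\,\de_iv^j$, with $\zeta$ supported in $K_\rho$ and $\|\zeta\|_{L^\infty}+\rho[\zeta]_\theta\le C\sqrt\rho$. So (\ref{loc1}) gives $|J(\Psi)|\le C\rho^\mu|K_{2\rho}|$. Combining these estimates with (\ref{KI}),
$$I(\rho/2)\le I(\rho)+C\rho^\mu I(8\rho).$$

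Fix a small $\rho_*$ and let $S_j=\max_{0\le i\le j}I(2^{-i}\rho_*)$. Then $S_3\le C$, and $S_{j+1}\le(1+C2^{-j\mu})S_j$ for $j\ge3$. Hence the $S_j$ are bounded. By (\ref{KI}) and the monotonicity of $K_\rho$ in $\rho$,
\begin{equation}\label{area}
|K_{2\rho}|\le C\rho^2\quad\textrm{for all small }\rho.
\end{equation}

Suppose that every circle $\de B_r$ with $\sqrt\rho/2<r<\sqrt\rho$ contains a point where $|v|<\rho$. Then each of them contains an arc of length $c\rho^{1/\theta}$ lying in $K_{2\rho}$. Thus $|K_{2\rho}|\ge c\rho^{1/2+1/\theta}=c\rho^{2-\mu}$, which contradicts (\ref{area}) for small $\rho$.
\end{proof}

At the same scales, the degree is positive.

\begin{lemma}\label{degree}
Let $\rho>0$ be small, and let $G\subset B_{2\sqrt\rho}$ be an open set with $|v|\ge\rho$ on $\de G$. If $v$ has a zero in $G$, then $\deg(v,G,0)\ge1$.
\end{lemma}

\begin{proof}
Suppose that $\deg(v,G,0)\le0$. Write $G_t=G\cap\{|v|<t\}$, and fix an integer $m$ with $m\mu\ge2$. Let $\sigma=4^{-l}\rho/2$ with $0\le l<m$.

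Choose $\psi\in C^\infty_c(G)$ equal to $1$ on $G_{3\sigma/2}$, and let $\Psi(x,p)=\psi(x)\phi(p/\sigma)$. For small $\ve$, the function $\Psi(x,v_\ve)$ equals $\phi(v_\ve/\sigma)$ on $G$ and vanishes elsewhere. The same is true with $v$ in place of $v_\ve$. By the integral formula for the degree,
$$J(\Psi)=\sigma^2\deg(v,G,0)\int\phi\le0.$$
The function $\zeta=\Psi(x,v)$ is supported in $K=\overline G\cap\{|v|\le\sigma\}$ and satisfies $\|\zeta\|_{L^\infty}+\sigma[\zeta]_\theta\le C$. Also $K^\sigma\subset G_{2\sigma}$, since a disc on which $|v|<2\sigma\le\rho$ cannot meet $\de G$. Lemma \ref{chain} and (\ref{loc2}) now give
$$\Lambda^{-1}|G_{\sigma/2}|\le\int\zeta f\le C\rho^\mu|G_{2\sigma}|.$$
Applying this for $l=0,\dots,m-1$, we obtain
$$|G_{4^{-m}\rho}|\le C\rho^{m\mu}|G|\le C\rho^3.$$
On the other hand, $G_{4^{-m}\rho}$ contains a disc of radius $c\rho^{1/\theta}$ about the zero of $v$. Since $2/\theta<3$, this is impossible for small $\rho$.
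\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
Fix $\rho_0$ so small that Lemmas \ref{circle} and \ref{degree} apply for all $\rho\le\rho_0$. This choice is independent of $\lambda$. Let $\rho_j=4^{-j}\rho_0$. For each $\lambda$, let $r_j=r_j(\lambda)$ be a radius given by Lemma \ref{circle} for $u_\lambda$ and $\rho_j$. Put
$$d_j(\lambda)=\deg(Du_\lambda,B_{r_j},0).$$
Since $Du_\lambda(0)=0$, Lemma \ref{degree} gives $d_j\ge1$. Now apply that lemma to the annulus $B_{r_j}\setminus\overline B_{r_{j+1}}$, with $\rho=\rho_{j+1}$. It shows that
\begin{equation}\label{drop}
d_j\ge d_{j+1},\ \textrm{ with equality only if $Du_\lambda$ has no zero in the annulus.}
\end{equation}
So $d_j$ is eventually constant, and $0$ is an isolated critical point of positive index. By Lemma \ref{index}, it is a strict local extremum and has index $1$.

It remains to make this uniform in $\lambda$. Fix $\lambda_0$, and suppose for definiteness that $u_{\lambda_0}$ has a minimum at $0$. Choose $j$ such that $u_{\lambda_0}>0$ and $Du_{\lambda_0}\neq0$ for $0<|x|\le\sqrt{\rho_j}$, and let $r=\sqrt{\rho_j}/2$. For $\lambda$ near $\lambda_0$ we have
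$$u_\lambda>0\quad\textrm{and}\quad|Du_\lambda-Du_{\lambda_0}|<|Du_{\lambda_0}|\qquad\textrm{for } r\le|x|\le2r.$$
Hence $d_j(\lambda)=1$. By (\ref{drop}), $0$ is the only critical point of $u_\lambda$ in $\overline B_r$. Since $u_\lambda>0$ on $\de B_r$, the minimum of $u_\lambda$ on $\overline B_r$ is attained only at $0$. Thus $u_\lambda>0$ for $0<|x|\le r$.

The sign is therefore locally constant in $\lambda$, and the radius is locally uniform. Since $\mathcal P$ is compact and connected, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{pde}}\label{secpde}

We work near a fixed point of $\Omega$, and now write $A$ and $f$ for $A(x,u,Du)$ and $f(x,u,Du)$.

\medskip\noindent
\emph{Step 1: convexity.} For $a$ in a small closed disc, let
$$u_a(\xi)=u(a+\xi)-u(a)-Du(a)\cdot\xi-\tfrac12A(a)(\xi,\xi).$$
This is a very weak solution with matrix $A_a(\xi)=A(a+\xi)-A(a)$. By the Lipschitz assumption,
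$$|A_a(\xi)|\le C\big(|\xi|+|Du(a+\xi)-Du(a)|\big)\le C'\big(|\xi|+|Du_a(\xi)|\big).$$
So Theorem \ref{convex} applies to this family. Replacing $(u,A)$ by $(-u,-A)$ if necessary, we may assume that $s=1$.

Let $\hat u=u+b|x|^2/2$ and $\hat A=A+bI$. We take the constant $b$ so large that $\hat A\ge I$ and $\kappa:=\det\hat A-f\ge1$. For all $a,x$ in a smaller disc $D$,
\begin{equation}\label{support}
\hat u(x)\ge\hat u(a)+D\hat u(a)\cdot(x-a)+\tfrac12\hat A(a)(x-a,x-a).
\end{equation}

\medskip\noindent
\emph{Step 2: the Legendre-Lewy transform.} This device is classical; see \cite{Sc}, and \cite{ZZ} for a recent use with H\"older data. By (\ref{support}), $\hat u$ is uniformly convex. So $y=D\hat u(x)$ is a homeomorphism from $D$ onto an open set $D^*$. Its inverse is the Lipschitz map $x(y)=Dw(y)$, where $w$ is the Legendre transform of $\hat u$. Taking Legendre transforms in (\ref{support}), we find that $W=D^2w$ satisfies
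\begin{equation}\label{Wbound}
0\le W\le\hat A^{-1}\quad\textrm{a.e.}
\end{equation}
The quantities $x$, $u$ and $Du=y-bx$ are Lipschitz functions of $y$. Hence, as functions of $y$, the matrix $\hat A$ is Lipschitz and $f,\kappa$ are $C^\alpha$.

Let $\hat u_\ve=\hat u*\eta_\ve$, and let $x_\ve$ be the inverse of $D\hat u_\ve$. For $\zeta\in C^\infty_c(D)$, a change of variables gives
$$\int\zeta\big(\det(D^2\hat u_\ve-\hat A)-f\big)dx=\int\zeta(x_\ve)\big(1-\tr(\hat A(x_\ve)Dx_\ve)\big)dy+\int\zeta\kappa\,dx.$$
The left hand side tends to zero. The maps $x_\ve$ are uniformly Lipschitz and converge locally uniformly to $x(y)$, so $Dx_\ve\to W$ weakly. Using the area formula in the last integral, we conclude that
\begin{equation}\label{dual}
1-\tr(\hat AW)+\kappa\det W=0\quad\textrm{a.e. in }D^*.
\end{equation}
With $S=\kappa^{-1}\cof\hat A=(1+f/\kappa)\hat A^{-1}$, this is equivalent to
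$$\det(S-W)=f/\kappa^2.$$

By (\ref{Wbound}), the matrix $S-W$ lies in the compact convex set $\mathcal E=\{C_0^{-1}I\le T\le C_0I\}$, for some $C_0$. As in \cite{Wa, TWWY}, we extend the operator from $\mathcal E$ to all matrices. Define
$$\bar F(T)=\tfrac12\min\{\tr(QT)\ |\ Q\in\Sym(2),\ \det Q=1,\ C_0^{-1}I\le Q\le C_0I\}.$$
Then $\bar F$ is concave and uniformly elliptic on $\Sym(2)$. On $\mathcal E$ it equals $\sqrt{\det T}$, the minimum being attained at $Q=\sqrt{\det T}\,T^{-1}$. Thus
$$\bar F\big(S(y)+D^2(-w)\big)=\sqrt f/\kappa\quad\textrm{a.e.}$$
Theorem \ref{ekc} now gives $w\in C^{2,\beta}_{\rm loc}(D^*)$ for some $\beta\in(0,\alpha)$.

\medskip\noindent
\emph{Step 3: $W$ is invertible.} Suppose that $W$ is singular at some point, which we translate to $y=0$. Write $W_0=W(0)$. Let $U$ be $w$ minus its second order Taylor polynomial at $0$, so that $U=O(|y|^{2+\beta})$. Since $\det W_0=0$, equation (\ref{dual}) can be written as
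\begin{equation}\label{lin}
\kappa\cof\big(S-\tfrac12(W+W_0)\big):D^2U=1-\tr(\hat A(y)W_0).
\end{equation}
Near $0$, this is a uniformly elliptic linear equation with continuous coefficients. Its right hand side does not involve $f$. It is Lipschitz and vanishes at $0$, so it is $O(|y|)$.

We claim that $\omega(r):=\sup_{B_r}|U|$ is $O(r^{5/2})$. Suppose not, and put $\gamma=2+\beta/2$. Fix a small $r_0$. For $t>0$, let $r_t\in(0,r_0]$ maximize
$$\frac{\omega(r)}{r^{5/2}+tr^\gamma}.$$
The maximum exists because $\omega(r)=o(r^\gamma)$. It tends to infinity as $t\to0$. So $r_t\to0$, and $\omega(r_t)\ge r_t^{5/2}$ for small $t$. The functions $U_t(y)=U(r_ty)/\omega(r_t)$ satisfy
$$\sup_{B_1}|U_t|=1,\qquad|U_t(y)|\le\max(|y|^\gamma,|y|^{5/2})\quad\textrm{for }|y|\le r_0/r_t.$$
They solve the rescaled equation (\ref{lin}), with right hand side $O(r_t^{1/2}|y|)$. By interior $W^{2,p}$ estimates, a subsequence converges locally uniformly to a nonzero entire solution of a homogeneous elliptic equation with constant coefficients. By Liouville's theorem, the limit is a polynomial of degree at most $2$. But it is $O(|y|^\gamma)$ at the origin with $\gamma>2$, a contradiction. This proves the claim.

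The interior gradient estimate for (\ref{lin}) now gives $|DU(y)|\le C|y|^{3/2}$. For $y$ in the kernel of $W_0$ we have $x(y)-x(0)=DU(y)$. Since $D\hat u\in C^\theta$, such $y$ satisfy
$$|y|\le C|x(y)-x(0)|^\theta\le C|y|^{3\theta/2}.$$
This is impossible for small $y\ne0$. Hence $W$ is invertible, and $u\in C^{2,\beta}_{\rm loc}(D)$.

\medskip\noindent
\emph{Step 4: the exponent $\alpha$.} Now $A$ and $f$ are $C^\alpha$ functions of $x$, and $H=D^2u-A$ is positive definite. For small $h\in\R^2$, write $\delta_hu=u(\cdot+h)-u$. Then
$$a_h:D^2\delta_hu=a_h:\delta_hA+\delta_hf,\qquad a_h=\tfrac12\cof\big(H+H(\cdot+h)\big).$$
The coefficients $a_h$ are uniformly elliptic and bounded in $C^\beta$, and the right hand side is $O(|h|^{\alpha-\beta})$ in $C^\beta$. The Schauder estimates give $[D^2\delta_hu]_\beta\le C|h|^{\alpha-\beta}$ locally. Hence $|\delta_h\delta_hD^2u|\le C|h|^\alpha$. Since $0<\alpha<1$, this means that $D^2u\in C^\alpha_{\rm loc}$. \qed

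\section{Closed hypersurfaces}\label{closed}

We finish with two global consequences. The first shows that the Nash-Kuiper theorem cannot hold in $C^{1,\theta}$, $\theta>2/3$, in any target. The second is a Hadamard theorem below $C^2$.

\begin{corollary}
Let $(M^n,g)$ be closed and connected, with $n\ge2$. Suppose that $g$ and $\bar g$ are smooth, and let $\theta>2/3$.
\begin{enumerate}
\item Let $q\in N$, and suppose that all sectional curvatures of $g$ exceed all sectional curvatures of $\bar g$ at $q$. Then for small $r$ there is no $C^{1,\theta}$ isometric immersion of $M$ into the ball $B_r(q)$.
\item Suppose that $N$ is complete and simply connected, with $\sec_{\bar g}\le0$. Then every $C^{1,\theta}$ isometric immersion $X:M\to N$ satisfying (\ref{pos}) is a smooth embedding onto the boundary of a convex body.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), such an immersion satisfies (\ref{pos}) when $r$ is small, so it is smooth by Theorem \ref{main}. At a point of the image farthest from $q$, all principal curvatures are at least $c/r$. The Gauss equation then gives $\sec_g\ge c^2r^{-2}-C$ at that point, which is false for small $r$.

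For (2), Theorem \ref{main} shows that $X$ is smooth with definite second fundamental form. In particular it has a global unit normal, so $M$ is orientable. A theorem of Alexander \cite{Al} states that a smooth immersion of a closed connected orientable hypersurface into such an $N$, with positive semidefinite second fundamental form, is an embedding onto the boundary of a convex body.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alexander, \emph{Locally convex hypersurfaces of negatively curved spaces}, Proc. Amer. Math. Soc. 64 (1977).

\bibitem{Bo} Yu. F. Borisov, \emph{The parallel translation on a smooth surface I--IV} and subsequent papers, Vestnik Leningrad. Univ. 13--15 (1958--1960).

\bibitem{Ca} L. Caffarelli, \emph{Interior a priori estimates for solutions of fully nonlinear equations}, Ann. of Math. 130 (1989).

\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

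\bibitem{CH} E. Calabi and P. Hartman, \emph{On the smoothness of isometries}, Duke Math. J. 37 (1970).

\bibitem{CHI} W. Cao, J. Hirsch and D. Inauen, \emph{$C^{1,\frac13-}$ very weak solutions to the two dimensional Monge-Amp\`ere equation}, arXiv:2310.06693.

\bibitem{CE} C. Conley and R. Easton, \emph{Isolated invariant sets and isolating blocks}, Trans. Amer. Math. Soc. 158 (1971).

\bibitem{CET} P. Constantin, W. E and E. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).

\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, Abel Symp. 7, Springer, 2012.

\bibitem{HV} P. Hornung and I. Vel\v{c}i\'c, \emph{Regularity of intrinsically convex $W^{2,2}$ surfaces and a derivation of a homogenized bending theory of convex shells}, arXiv:1506.02571.

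\bibitem{IL} D. Inauen and M. Lewicka, \emph{Flexibility for the Monge-Amp\`ere system implies flexibility for isometric immersions into Riemannian manifolds}, arXiv:2611.24712.

\bibitem{Ku} N. Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. 17 (1955).

\bibitem{La} F. Labourie, \emph{Immersions isom\'etriques elliptiques et courbes pseudo-holomorphes}, J. Differential Geom. 30 (1989).

\bibitem{LP} M. Lewicka and M. R. Pakzad, \emph{Convex integration for the Monge-Amp\`ere equation in two dimensions}, Anal. PDE 10 (2017).

\bibitem{Li} P.-L. Lions, \emph{A remark on Bony maximum principle}, Proc. Amer. Math. Soc. 88 (1983).

\bibitem{Lu} S. Lu, \emph{On Weyl's embedding problem in Riemannian manifolds}, arXiv:1608.07539.

\bibitem{Mc} C. McCord, \emph{On the Hopf index and the Conley index}, Trans. Amer. Math. Soc. 313 (1989).

\bibitem{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).

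\bibitem{NN} I. Newell and L. Nguyen, \emph{Cartan's and Gauss's equations and rigidity theorems for isometric embeddings in low Sobolev regularity}, arXiv:2607.02412.

\bibitem{Pa} M. R. Pakzad, \emph{Convexity of weakly regular surfaces of distributional nonnegative intrinsic curvature}, J. Funct. Anal. 287 (2024).

\bibitem{Po} A. V. Pogorelov, \emph{Extrinsic geometry of convex surfaces}, Amer. Math. Soc., 1973.

\bibitem{Sc} F. Schulz, \emph{Regularity theory for quasilinear elliptic systems and Monge-Amp\`ere equations in two dimensions}, Lecture Notes in Math. 1445, Springer, 1990.

\bibitem{Ta} M. Taylor, \emph{Existence and regularity of isometries}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{TWWY} V. Tosatti, Y. Wang, B. Weinkove and X. Yang, \emph{$C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry}, Calc. Var. Partial Differential Equations 54 (2015).

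\bibitem{Wa} Y. Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett. 19 (2012).

\bibitem{Yo} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936).

\bibitem{ZZ} X. Zhou and R. Zhu, \emph{Interior $C^{2,\alpha}$ regularity for convex solutions of the 2-Hessian equation}, arXiv:2608.24604.

\end{thebibliography}

\end{document}
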